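\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title{Minimal foliations without small divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Foliations of a torus by minimal hypersurfaces are fragile. Moser's persistence theorem for them needs a Diophantine condition and a perturbation that is small in many derivatives.

In this paper, we prove that a minimal foliation with dense and uniformly stable leaves survives every $C^2$-small change of the metric, in any dimension. This covers all smooth minimal foliations with dense leaves and expanding holonomy. The Jacobi operator cannot be inverted here. Instead we combine a conservation law with the ordered families and the Harnack inequality that underlie the construction of ghost circles.

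The method also gives a global result: in a closed $3$-manifold, every smooth foliation with dense leaves that is transverse to a Killing field is isotopic to a minimal one. Finally, we show that no universal bound exists for the mean curvature with which a taut foliation of a hyperbolic $3$-manifold can be realized. This answers a question of Calegari.
\end{abstract}

\section{Introduction and outline}\label{intro}

We study codimension-one foliations whose leaves are minimal hypersurfaces, and we ask for which metrics a given foliation can be brought into this form. Let us begin with two examples.

The first is the foliation of a flat torus by parallel hyperplanes. After a change of the metric, Aubry--Mather theory still provides an ordered family of minimizers with the same direction, but this family may have gaps \cite{Moser86,Bangert}. Moser \cite{Moser88} proved that there are no gaps when the direction is Diophantine and the perturbation is small in sufficiently many derivatives. Already for curves, a condition of this kind is necessary \cite{Mather}. Min-max criteria for the absence of gaps were recently given by Nguyen \cite{Nguyen}.

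The second example is the weak stable foliation of the geodesic flow of a closed hyperbolic surface. Its leaves are minimal for the Sasaki metric, and one might expect it to be just as fragile. It will turn out that it survives all $C^2$-small perturbations.

For a foliation $\F$ of a closed manifold $M$, let $\MM(\F)$ be the set of metrics for which $\F$ is topologically isotopic to a foliation by minimal hypersurfaces. Sullivan \cite{Sullivan79} proved that $\MM(\F)\neq\emptyset$ when $M$ is oriented and $\F$ is smooth, co-oriented and taut. In dimension three, Calegari \cite[Section 4]{Calegari} posed the following problems.
\begin{itemize}
\item[(a)] Characterize $\MM(\F)$.
\item[(b)] What prevents several taut foliations from being minimal for the same metric?
\item[(c)] In a hyperbolic $3$-manifold, is the infimum of the mean curvature with which a taut foliation can be realized bounded independently of $\F$ and $M$?
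\end{itemize}

Our main result is a persistence theorem. Uniform stability means that the Jacobi operators of the leaves have a common spectral gap in $L^2$; see Section \ref{setup}.

\begin{theorem}[Persistence]\label{main}
Let $\F$ be a co-oriented foliation of a closed connected Riemannian manifold $(M,g)$ whose leaves are minimal, dense and uniformly stable hypersurfaces. For every $\varepsilon>0$ there is a $\delta_0>0$ with the following property. If $g'$ is a smooth metric with $\|g'-g\|_{C^2}<\delta_0$, then there is a homeomorphism $h$ of $M$, isotopic to the identity and moving points by less than $\varepsilon$, such that the leaves of $h(\F)$ are minimal and uniformly stable for $g'$.
\end{theorem}

The stability hypothesis follows from a condition that does not involve the metric. We call a smooth foliation \emph{expanding} if, at every point, the derivatives of the holonomy maps onto a fixed compact transversal are unbounded.

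\begin{theorem}\label{expanding}
If a smooth expanding foliation has minimal leaves, then they are uniformly stable. Hence, if $M$ is oriented and $\F$ is smooth, co-oriented, expanding and has dense leaves, then $\MM(\F)$ has nonempty interior in the $C^2$ topology.
\end{theorem}

Appendix \ref{examples} gives such foliations on manifolds of hyperbolic type. In the presence of a symmetry we do not need to start near a minimal foliation.

\begin{theorem}\label{killing}
Let $(M,g)$ be a closed connected $3$-manifold with a Killing field $X$, and let $\F$ be a smooth foliation transverse to $X$ with dense leaves. Then $g\in\MM(\F)$. If $\F$ has no invariant transverse measure, then $g$ is an interior point of $\MM(\F)$ in the $C^2$ topology.
\end{theorem}

For example, let $M$ be a Seifert manifold whose fibres are the orbits of a circle action. Then any invariant metric serves simultaneously for all smooth foliations with dense leaves that are transverse to the fibres. So there is no obstruction in (b) for this class. If the Euler number is nonzero, the fibre is torsion in homology, and the last hypothesis of Theorem \ref{killing} holds automatically.

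Our last result settles (c) in the negative.

\begin{theorem}\label{nobound}
For every $\Lambda>0$ there is a closed hyperbolic $3$-manifold that fibres over the circle, such that every smooth foliation isotopic to the fibration has a point where its mean curvature exceeds $\Lambda$ in absolute value.
\end{theorem}

That short geodesics can obstruct minimal fibrations goes back to Hass and Thurston; see \cite{Hass} and \cite{HW}. Hass also excludes fibrations that are approximately minimal. Theorem \ref{nobound} uses the same kind of manifold and excludes every fixed bound.

To our knowledge, Moser's theorem and its variants were the only persistence results for minimal foliations of codimension one. Gromov's stability theorem \cite{Gromov}, developed further by Lowe \cite{Lowe}, concerns foliations of Grassmann bundles, for which the Jacobi operator $L$ of the leaves is invertible on bounded functions. For a smooth minimal foliation of codimension one this never happens, because $\int_M Lf=0$ for every smooth $f$.

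We therefore follow the strategy by which Mramor and Rink \cite{MR} construct ghost circles for lattice recurrence relations. The unknown is a whole ordered family. It is evolved by an order-preserving parabolic flow, it is given a Lipschitz parametrization by a Harnack inequality, and it is passed to the limit as a family. From Aubry--Mather theory we also take the summability of gaps, which is due to Moser \cite{Moser86}. What we lose is the commutativity of the shifts, and with it any notion of mean action. Its place is taken by the divergence theorem for the unit normal of the family. This yields an a priori bound that involves no small divisors; see Proposition \ref{small}.

We do not solve (a) in full. In particular, we do not decide whether a closed hyperbolic $3$-manifold can have a minimal foliation in its hyperbolic metric.

Section \ref{setup} fixes the notation, and Section \ref{ordered} treats ordered families in general. Theorems \ref{main}, \ref{expanding}, \ref{killing} and \ref{nobound} are proved in Sections \ref{persistence}, \ref{holonomy}, \ref{symmetry} and \ref{fibrations} respectively.

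\section{Problem setup}\label{setup}

Throughout, $M$ is closed and connected, and metrics are smooth. Foliations are co-oriented and of codimension one. Their leaves are smooth, with derivatives of all orders that vary continuously in $M$. We call a foliation \emph{smooth} if it is also smooth transversally.

Let $\nu$ be the positive unit normal of $\F$. The mean curvature of a leaf is the divergence of $\nu$ along it. Its Jacobi operator is $L=\Delta+q$, where $q=|A|^2+\mathrm{Ric}(\nu,\nu)$. The symbols $\nabla$ and $\Delta$ act along the leaves. The hypotheses of Theorem \ref{main} are the following.
\begin{itemize}
\item[\bf A.] Every leaf is minimal for $g$.
\item[\bf B.] Every leaf is dense in $M$.
\item[\bf C.] There is a $\sigma>0$ such that, for every leaf $\ell$ and all $f\in C_c^\infty(\ell)$,
\[
\int_\ell \big(|\nabla f|^2-qf^2\big)\ \ge\ \sigma\int_\ell f^2 .
\]
\end{itemize}
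We always assume that $\F$ is smooth or satisfies A.

Fix a smooth vector field $X$ that is positively transverse to $\F$, and let $\Phi_t$ be its flow. A function $u:M\to\R$ defines the map
\[
h(x):=\Phi_{u(x)}(x).
\]
If $u$ is $C^2$ along a leaf, then $h$ immerses this leaf as a hypersurface transverse to $X$, which we call the \emph{graph} of $u$. Let $H_{g'}[u](x)$ be its mean curvature at $h(x)$ for a metric $g'$. In local coordinates on the leaf,
\[
H_{g'}[u]=-a^{ij}(x,u,\nabla u)\,\p_{ij}u+a^0(x,u,\nabla u).
\]
This operator is uniformly elliptic, and its coefficients have bounded first derivatives, as long as $u$ and $\nabla u$ are bounded and $g'$ stays in a small $C^2$ neighbourhood of $g$. All bounds are uniform over the leaves, because $M$ is compact. Under condition A, we have $H_g[0]=0$, and the linearization at $(g,0)$ is
\begin{equation}\label{lin}
w\mapsto -L(\rho w),\qquad \rho:=g(X,\nu)>0 .
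\end{equation}
We fix $0<\alpha<1$ and write $\|u\|_{2,\alpha}$ for the supremum of the local $C^{2,\alpha}$ norms of $u$ on the leaves. Standard elliptic and parabolic estimates \cite{GT,LSU} are used freely.

We will often compare neighbouring leaves. Let $D(x)$ be the disc of a small fixed radius $r$ around $x$ in its leaf, and let $x'=\Phi_s(x)$ with $0<s\le s_0$ small. The leaf through $x'$ is locally the graph of a function $s(y)$ over $D(x)$, with $s(x)=s$. Put $y':=\Phi_{s(y)}(y)$ and
\begin{equation}\label{v}
v(y):=s(y)+u(y').
\end{equation}
The graph of $v$ is a piece of the graph of $u$ over the leaf of $x'$. Hence $H_{g'}[v](y)=H_{g'}[u](y')$. Moreover,
\begin{equation}\label{comparable}
C^{-1}s\le s(y)\le Cs,\qquad |\nabla s(x)|\le Cs .
\end{equation}
This is clear if $\F$ is smooth. Under A it is Harnack's inequality, since $s(y)$ is a positive difference of two solutions of the minimal surface equation. In particular $\nu$ is Lipschitz, and $\F$ has bi-Lipschitz charts, as observed by Solomon \cite{Solomon}.

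\section{Ordered families}\label{ordered}

\begin{definition}
A function $u:M\to\R$ is \emph{ordered} if $s\mapsto s+u(\Phi_s x)$ is nondecreasing for every $x\in M$.
\end{definition}

This says that the graphs of $u$ over different leaves do not cross. In this section we consider ordered solutions of
\begin{equation}\label{eq}
H_{g'}[u]+\beta(u)=0 ,
\end{equation}
where the restoring force $\beta:\R\to\R$ is odd, nondecreasing and Lipschitz.

\subsection{A Harnack inequality}

\begin{lemma}\label{harnack}
Let $u$ be a continuous ordered solution of \eqref{eq} with $\|u\|_{2,\alpha}<\infty$.
\begin{itemize}
\item[(i)] Suppose that $\beta'\ge\mu>0$. Then $h$ is a homeomorphism. The function $U:=u\circ h^{-1}$ and the $g'$-unit normal $N$ of the graphs are Lipschitz on $M$.
\item[(ii)] Suppose that $\beta(u)\equiv0$ and that B holds. Then $h$ is a homeomorphism isotopic to the identity, and $h(\F)$ is a minimal foliation for $g'$.
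\end{itemize}
\end{lemma}

\begin{proof}
Let $v$ be as in \eqref{v} and put $w:=v-u$. Then $w\ge0$ on $D(x)$, and $w(x)$ is the flow time from $h(x)$ to $h(x')$. Write
\[
\beta(u(y))-\beta(u(y'))=c(y)\big(u(y)-u(y')\big)=c(y)\big(s(y)-w(y)\big),
\]
with $c$ bounded. In case (i) we may take $c\ge\mu$, and in case (ii) we take $c=0$. Subtracting the equations for $u$ and $v$ gives
\[
\mathcal{A}w=c(y)\,s(y).
\]
Here $\mathcal{A}w=H_{g'}[v]-H_{g'}[u]+cw$ is a linear, uniformly elliptic operator with bounded coefficients and H\"older leading coefficients.

(i) Since $w\ge0$, we keep the inequality $\mathcal{A}w\ge C^{-1}\mu s$ if we add a large constant to the zeroth order coefficient. Comparison with a small multiple of $\mu s\,(r^2-\mathrm{dist}(x,y)^2)$ then gives $s\le C_\mu w(x)$. Harnack's inequality and the interior gradient estimate give $|\nabla w(x)|\le C(w(x)+s)$. Together,
\[
s+|\nabla w(x)|\le C_\mu\, w(x).
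\]
So $h$ is strictly increasing along each flow line. It is continuous and $u$ is bounded, hence $h$ is a homeomorphism. The last estimate also shows that $U$ and $N$ are Lipschitz along flow lines. They are Lipschitz along the graphs, which are uniformly transverse to $X$. Hence they are Lipschitz on $M$.

(ii) Let $Z$ be the set of points that lie in the interior of a flow segment on which $s+u(\Phi_sx)$ is constant. If $w(x)=0$, then $w\equiv0$ on $D(x)$ by Harnack's inequality. Therefore $Z$ is open and is a union of leaves. By B it is empty or equal to $M$. The second case is impossible, because $u$ is bounded.

So $h$ is again strictly increasing along flow lines, and $x\mapsto\Phi_{tu(x)}(x)$, $0\le t\le1$, is an isotopy. The graphs are minimal, so they are smooth with uniform estimates.
\end{proof}

\subsection{A conservation law}

Let $\omega$ be the Lipschitz $1$-form with kernel $T\F$ and $\omega(X)=1$. We write $\omega_U(y)$ for $(\Phi_t^*\omega)(y)$ evaluated at $t=-U(y)$. Divergences, norms and the duals $N^\flat$ are taken with respect to $g'$.

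\begin{lemma}\label{conservation}
In case (i) of Lemma \ref{harnack}, we have almost everywhere
\begin{equation}\label{two}
\dv N=-\beta(U),\qquad dU=\omega_U-b\,N^\flat,\qquad b\ge0 .
\end{equation}
The function $b$ is comparable to the Jacobian of $h^{-1}$, with constants that do not depend on $\beta$ and are uniform when $u$ and $\nabla u$ are uniformly bounded. Moreover $\int_M\beta(U)=0$, and $u$ has a zero.
\end{lemma}

\begin{proof}
At a point where the unit field $N$ is differentiable, its divergence equals the mean curvature of the graph through that point. This gives the first identity. Integrating it gives $\int_M\beta(U)=0$, so the continuous function $u$ vanishes somewhere.

The map $k:=h^{-1}$ is given by $k(y)=\Phi_{-U(y)}(y)$. Hence $k^*\omega=\omega_U-dU$. Since $k$ sends graphs to leaves, $k^*\omega$ annihilates the tangent spaces of the graphs, so $k^*\omega=bN^\flat$. Evaluating on $X$ gives
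\[
b\,N^\flat(X)=1-dU(X).
\]
The right hand side is nonnegative, because $k$ is increasing along flow lines. The Jacobian of $k$ is $1-dU(X)$ times a Jacobian of the flow.
\end{proof}

\subsection{Convergence of ordered families}

\begin{lemma}\label{limits}
Let $u_k$ be ordered solutions of \eqref{eq} for data $(g_k,\beta_k)$, with $\|u_k\|_{2,\alpha}$ bounded. Suppose that $g_k\to g'$ in $C^2$ and $\beta_k\to\beta$ locally uniformly. After passing to a subsequence, the functions
\[
u^+(x):=\limsup_{k\to\infty,\ y\to x}u_k(y),\qquad u^-(x):=\liminf_{k\to\infty,\ y\to x}u_k(y)
\]
are ordered solutions for $(g',\beta)$ with the same bound, and
\begin{equation}\label{summable}
\int_\ell(u^+-u^-)<\infty\quad\text{for every leaf }\ell .
\end{equation}
If $u^+=u^-$, then this function is continuous, and $u_k$ and $\nabla u_k$ converge uniformly.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many boxes with coordinates $(\xi,y)$ in which $X=\p_y$. In each box the plaques are graphs $y=Y(\xi,z)$, increasing in a parameter $z$. The graph of $u_k$ over the plaque $z$ is given by $Y_k(\xi,z)=Y(\xi,z)+u_k$. It is nondecreasing in $z$ and bounded in $C^{2,\alpha}$ with respect to $\xi$.

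Pass to a subsequence for which $Y_k(\cdot,z)$ converges in $C^2$ for all rational $z$ and in all boxes. By monotonicity, $Y+u^+$ and $Y+u^-$ are the right and left limits in $z$ of the limit functions. These one-sided limits also exist in $C^2$, so $u^\pm$ solve the limit equation. Monotonicity also gives
\begin{equation}\label{disjoint}
u^+(x)\le s+u^-(\Phi_sx)\quad\text{for all } s>0 .
\end{equation}

We claim that $(x,t)\mapsto\Phi_t(x)$ is injective on $\{x\in\ell,\ u^-(x)<t<u^+(x)\}$. Indeed, if $\Phi_t x=\Phi_{t'}x'$ with $t>t'$, then $x'=\Phi_{t-t'}x$, and \eqref{disjoint} gives $t<u^+(x)\le t-t'+u^-(x')<t$. The Jacobian of this map is bounded from below and $M$ has finite volume. This proves \eqref{summable}.

If $u^+=u^-$, then continuity and uniform convergence follow from the compactness of $M$. The gradients converge by interpolation.
\end{proof}

Inequality \eqref{summable} expresses that the gaps of the limit family have finite volume.

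\section{Persistence}\label{persistence}

In this section we assume A, B and C. We fix a small $\eta>0$ and consider metrics with $\delta:=\|g'-g\|_{C^2}\le\eta$. Since $H_g[0]=0$, there is a constant $K$, independent of $\eta$ and $g'$, with $|H_{g'}[\pm\eta]|\le K\eta/2$. For $0\le\mu\le1$ we choose the restoring force
\[
\beta(t):=\mu t+K(t-\eta/2)_+-K(-t-\eta/2)_+ .
\]
Then the constant $\eta$ is a supersolution of \eqref{eq}, and $-\eta$ is a subsolution. Constants $C$ below are independent of $\eta$, $\mu$ and $g'$.

By a \emph{small solution} we mean an ordered solution of \eqref{eq} with $|u|\le\eta$ and $|\nabla u|\le1$. Interior estimates and interpolation show that small solutions satisfy
\begin{equation}\label{apriori}
\|u\|_{2,\alpha}\le C,\qquad |\nabla u|+|\nabla^2u|\le C\eta^{\alpha/(2+\alpha)} .
\end{equation}

\subsection{An order-preserving flow}

\begin{proposition}\label{existence}
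If $\eta$ is small enough, a small solution exists for all $g'$ and $\mu$ as above.
\end{proposition}

\begin{proof}
On every leaf, we solve
\[
\p_tu=-H_{g'}[u]-\beta(u),\qquad u(\cdot,0)=\eta .
\]
By the comparison principle, $u$ decreases in $t$ and stays above $-\eta$. As long as $|\nabla u|\le1$, parabolic estimates give \eqref{apriori}. For small $\eta$ the gradient therefore never reaches $1$, and the solution exists for all time.

The functions $u$ and $\p_t u$ are continuous on $M\times[0,\infty)$. Indeed, let $x_k\to x$ and pull back the solutions on the leaves of $x_k$, along the holonomy, to compact subsets of the universal cover of the leaf of $x$. Every limit is a bounded solution on that cover with the same initial value, and such a solution is unique.

We show that $u(\cdot,t)$ is ordered. Let
\[
m(t):=\max\{u(x,t)-u(\Phi_sx,t)-s\ :\ x\in M,\ 0\le s\le2\eta\}.
\]
Then $m\ge0$ and $m(0)=0$. Suppose that $m=m(t)>0$ is attained at $(x,s)$. Then $0<s<2\eta$ and $u(x)>u(x')$. With $v$ as in \eqref{v}, the function $u-v$ has the local maximum $m$ at $x$. Hence
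\[
H_{g'}[u](x)\ge H_{g'}[v+m](x)\ge H_{g'}[v](x)-Cm=H_{g'}[u](x')-Cm .
\]
Also $\beta(u(x))\ge\beta(u(x'))$. So $\p_t(u(x)-u(x'))\le Cm$ at every maximizer, and Gronwall's inequality gives $m\equiv0$. For $s>2\eta$ the ordering inequality is trivial.

As $t\to\infty$, the solution decreases to a stationary one on every leaf. This limit is ordered and satisfies \eqref{apriori}.
\end{proof}

\subsection{Absence of gaps}

\begin{proposition}\label{nogaps}
If $\eta$ is small enough, then small solutions are continuous. Every sequence of small solutions with convergent data has a subsequence that converges uniformly, together with its gradients, to a small solution.
\end{proposition}

\begin{proof}
Apply Lemma \ref{limits}, using a constant sequence for the first statement. We must show that $w:=u^+-u^-$ vanishes on each leaf $\ell$. It is bounded and integrable by \eqref{summable}, so $w\in L^2(\ell)$.

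Subtracting the equations for $u^+$ and $u^-$ and using \eqref{lin}, we find
\[
-L(\rho w)+Ew+cw=0,\qquad 0\le c\le K+1 .
\]
Here $E$ is a linear second order operator. By \eqref{apriori} and $\delta\le\eta$, its coefficients tend to zero uniformly as $\eta\to0$. Summing local elliptic estimates over $\ell$ gives $\|w\|_{W^{2,2}}\le C\|w\|_{L^2}$. Since $\ell$ is complete, condition C applies to $\rho w$. It gives
\[
\sigma\|\rho w\|_{L^2}^2\le-\int_\ell\rho w\,L(\rho w)\le-\int_\ell\rho w\,Ew\le o(1)\,\|w\|_{L^2}^2 .
\]
For small $\eta$ this forces $w=0$.
\end{proof}

From now on $\eta$ is fixed.

\subsection{The a priori bound}

It remains to remove the restoring force. The next result is the heart of the proof. It requires no relation between $\delta$ and $\mu$.

\begin{proposition}\label{small}
Let $u_k$ be small solutions for $(g_k,\mu_k)$, where $\mu_k>0$, $\mu_k\to0$ and $g_k\to g$ in $C^2$. Then $u_k\to0$ uniformly.
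\end{proposition}

\begin{proof}
We first prove that every small solution with $\mu>0$ satisfies
\begin{equation}\label{key}
\int_{\{0<u<\tau\}}|\nabla u|^2\ \le\ C\tau(\delta+\tau)\qquad\text{for all }\tau>0 ,
\end{equation}
where the integral is with respect to the volume of $M$.

Lemmas \ref{harnack} and \ref{conservation} apply. Let $\nu'$ be the $g'$-unit normal of $\F$. It is Lipschitz, and $|\dv\nu'|=|H_{g'}[0]|\le C\delta$. We have $\omega=a\,\nu'^\flat$ with $a\ge C^{-1}$, and $|\omega_U-\omega|\le C|U|$. Since $N$ and $\nu'$ are unit vectors, \eqref{two} gives
\begin{align*}
dU(N-\nu')&=-\tfrac12(a+b)\,|N-\nu'|^2+O\big(|U|\,|N-\nu'|\big)\\
&\le-\tfrac12\,b\,|N-\nu'|^2+CU^2 .
\end{align*}
Let $\chi:=\min(U_+/\tau,1)$. The divergence theorem for the Lipschitz field $\chi\,(N-\nu')$ reads
\[
0=-\int_M\chi\,\beta(U)-\int_M\chi\dv\nu'+\frac1\tau\int_{\{0<U<\tau\}}dU(N-\nu').
\]
Because $\chi\,\beta(U)\ge0$, we conclude that
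\[
\int_{\{0<U<\tau\}}b\,|N-\nu'|^2\le C\tau(\delta+\tau).
\]
Now $|\nabla u(x)|\le C\big(|N-\nu'|(h(x))+|u(x)|\big)$, and $b$ is comparable to the Jacobian of $h^{-1}$. A change of variables gives \eqref{key}.

By Proposition \ref{nogaps}, it suffices to show that any uniform limit $u$ of the $u_k$ is zero. Such a limit is a small solution for $g$ and $\mu=0$. It has a zero, because every $u_k$ has one. By Fatou's lemma it satisfies \eqref{key} with $\delta=0$.

We claim that $\nabla u$ vanishes at every zero of $u$. If it does not vanish at a zero $x_0$, then by continuity $u$ crosses the value $0$ with a definite slope on every plaque near $x_0$. Since the charts of $\F$ are bi-Lipschitz, the left hand side of \eqref{key} is then at least a positive multiple of $\tau$ for small $\tau$. The right hand side is $C\tau^2$, which is a contradiction.

Let $\ell$ be a leaf on which $u$ has a zero. Both $u$ and $0$ solve \eqref{eq} for $g$, so $u$ solves a homogeneous linear elliptic equation with bounded coefficients on $\ell$. If $u$ did not vanish identically on $\ell$, we could take a disc in $\{u\ne0\}$ with a zero of $u$ on its boundary. Hopf's lemma would give $\nabla u\neq0$ at that zero. Hence $u=0$ on $\ell$, and $u=0$ on $M$ by B.
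\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0<\varepsilon'\le\eta/2$. By Propositions \ref{existence} and \ref{small}, there is a $\delta_0>0$ such that for $\delta<\delta_0$ and $0<\mu<\delta_0$ there is a small solution with $|u|\le\varepsilon'$. Fix $g'$ and let $\mu\to0$. Proposition \ref{nogaps} gives a continuous ordered function $u$ with $|u|\le\varepsilon'$ and $H_{g'}[u]=0$. By Lemma \ref{harnack}(ii), the foliation $h(\F)$ is minimal for $g'$ and isotopic to $\F$. If $\varepsilon'$ is small, then $h$ moves points by less than $\varepsilon$.

Finally, $\nabla u$ and $\nabla^2u$ are small with $\varepsilon'$, by interpolation. So $h$ is almost an isometry on each leaf, and it carries $q$ to a function uniformly close to the new potential. Condition C therefore holds for $h(\F)$, with $\sigma/2$, once $\varepsilon'$ and $\delta_0$ are small.
\end{proof}

\section{Uniform stability and holonomy}\label{holonomy}

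In this section $\F$ is smooth. In a chart with transverse coordinate $z$, put $\varphi:=1/|dz|$. A change of transverse coordinate multiplies $\varphi$ by a constant on each plaque. So $\kappa:=\nabla\log\varphi$ is a well-defined vector field tangent to $\F$.

\begin{lemma}\label{conformal}
Let $p\ge0$. Suppose there are leaves $\ell_k$ and functions $f_k\in C_c^\infty(\ell_k)$ with $\int f_k^2=1$ and $\int|\nabla f_k-\frac p2f_k\kappa|^2\to0$. Then there is a nonzero transverse Radon measure $m_0$ with
\begin{equation}\label{conf}
m_0(\gamma(I))=\int_I(\gamma')^p\,dm_0
\end{equation}
for every holonomy map $\gamma$ and every interval $I$ in its domain.
\end{lemma}

\begin{proof}
View $f_k^2\,dA$ as probability measures on $M$, and let $m$ be a weak limit. For a smooth field $Y$ tangent to $\F$, the leafwise divergence of $f_k^2Y$ integrates to zero. In the limit this gives
\[
\int_M(\dv_{\F}Y+p\,\kappa\cdot Y)\,dm=0 .
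\]
In a chart the integrand is $\varphi^{-p}\dv_\F(\varphi^pY)$. Hence $m=\varphi^p\,dA\otimes m_0(dz)$ in that chart. Replacing $z$ by $\gamma(z)$ replaces $\varphi$ by $\varphi/\gamma'$, and \eqref{conf} follows.
\end{proof}

The expansion argument in the next proof is Sullivan's \cite{Sullivan83}. Its use for conformal measures in dimension one is also found in \cite{DKN}.

\begin{proof}[Proof of Theorem \ref{expanding}]
Since all leaves are minimal, $L\varphi=0$. Equivalently, $\dv_\F\kappa+|\kappa|^2+q=0$, and an integration by parts gives
\[
\int_\ell\big(|\nabla f|^2-qf^2\big)=\int_\ell|\nabla f-f\kappa|^2 .
\]
If C fails, Lemma \ref{conformal} thus provides a measure $m_0$ with exponent $p=2$.

Let $T$ be a compact transversal that meets every leaf, contained in a slightly larger open one. By compactness, there are a $\rho_0>0$ and finitely many holonomy maps with the following property. For each $z\in T$, one of them sends $z$ into $T$ and has derivative at least $2$ on the $\rho_0$-neighbourhood of $z$.

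Compose $k$ of these maps along the orbit of $z$, and pull back the $\rho_0$-neighbourhood of the endpoint. We obtain an interval $I_k\ni z$. The lengths of the intermediate intervals decay geometrically, so the composition has bounded distortion on $I_k$. Its derivative is therefore comparable to $|I_k|^{-1}$, and $z$ has distance comparable to $|I_k|$ from both ends of $I_k$. By \eqref{conf},
\[
m_0(I_k)\le C|I_k|^2 .
\]
So the lower density of $m_0$ with respect to Lebesgue measure is zero at every point of $T$. By the differentiation theorem for Radon measures, this density is positive or infinite $m_0$-almost everywhere. Hence $m_0(T)=0$, and then $m_0=0$ by \eqref{conf}. This contradiction proves C.

For the last statement, note that a foliation with dense leaves is taut. By \cite{Sullivan79} it is minimal for some smooth metric, and Theorem \ref{main} applies to that metric.
\end{proof}

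\section{Foliations transverse to a Killing field}\label{symmetry}

This section and the next use the regularity theory of almost minimizers \cite{Tamanini}, in the following form.
\begin{itemize}
\item[(R)] Let $E_k$ be open sets with $C^2$ boundary in a Riemannian $3$-manifold. Suppose that, for a fixed $\Lambda$, every compactly supported change of $E_k$ to a set $E$ lowers the perimeter by at most $\Lambda\vol(E\triangle E_k)$. Then a subsequence converges locally to a set with $C^1$ boundary, and the boundaries converge locally in $C^1$.
\end{itemize}
By the divergence theorem, the hypothesis of (R) holds when $\p E_k$ is a leaf of a $C^2$ foliation of the ambient space with mean curvature at most $\Lambda$ in absolute value.

\begin{proof}[Proof of Theorem \ref{killing}]
We use the Killing field $X$ to define graphs. Then $H:=H_g$ satisfies $H[u+c]=H[u]$ for constants $c$. For $\mu>0$ we consider solutions of
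\begin{equation}\label{cap}
H[u]+\mu u=0
\end{equation}
for which $u$ and $\nabla u$ are bounded on $M$. Interior estimates then bound $\|u\|_{2,\alpha}$.

\emph{Step 1: ordering.} The linearization of $H$ has no zeroth order term. By the maximum principle, such a solution satisfies $|\mu u|\le\sup|H[0]|$, and it is unique on each leaf and on its universal cover. As in Proposition \ref{existence}, uniqueness implies that $u$ is continuous on $M$.

If $u$ were not ordered, then $u(x)-u(\Phi_sx)-s$ would have a positive maximum over $x\in M$ and $s\ge0$. At that point $H[u](x)\ge H[u](x')$, so $u(x)\le u(x')$ by \eqref{cap}. This is a contradiction. Hence Lemmas \ref{harnack}(i) and \ref{conservation} apply.

\emph{Step 2: a bound for $u$.} We have $\int_MU=0$, so $\int_MU\chi(U)\ge0$ for every nondecreasing function $\chi$. The divergence theorem for $(U-t)_+N$ gives
\[
\int_{\{U>t\}}dU(N)=\mu\int_MU\,(U-t)_+\ge0 .
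\]
Since the $\Phi_t$ are isometries, $|\omega_U|\le C$. By \eqref{two}, $dU(N)\le C-b$ and $|dU|\le C+b$. Therefore
\[
\int_{\{U>t\}}|dU|\le C\vol\{U>t\}.
\]
Put $a(t):=\int_M(U-t)_+$, so that $a'(t)=-\vol\{U>t\}$ almost everywhere. For $t$ at least a median $t_0$ of $U$, the Sobolev inequality gives $a\le C|a'|^{4/3}$. So $a(t_0)\le C$, and $a^{1/4}$ decreases at a definite rate until it vanishes. Thus $U\le t_0+C$. The lower bound $U\ge t_0-C$ is proved in the same way. As $u$ has a zero, we obtain $|u|\le C$ independently of $\mu$.

\emph{Step 3: a bound for $\nabla u$.} Suppose that $\mu_k$ is bounded and $|\nabla u_k(x_k)|\to\infty$. Unwrap a flow box around a limit point of $x_k$ to a cylinder $D\times\R$, with coordinates $(\xi,y)$ and $X=\p_y$. The graphs of $u_k$ over the plaques of $x_k$ have bounded height and bounded mean curvature, and their vertical translates foliate the cylinder.

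By (R), a subsequence converges in $C^1$ to a surface $\Sigma$ of bounded height. Its mean curvature is $\mathsf{H}=-\mu\,(y-Y(\xi))$, where $y=Y(\xi)$ is the limit plaque and $\mu=\lim\mu_k\ge0$. In particular $\Sigma$ is smooth. The function $\Theta:=g(X,N)$ is nonnegative on $\Sigma$ and vanishes at some point. Since $X$ is a Killing field,
\[
-L_\Sigma\Theta-(N\mathsf{H})\,\Theta=-X\mathsf{H}=\mu\ge0 ,
\]
where $L_\Sigma$ is the Jacobi operator of $\Sigma$. By the strong maximum principle, $\Theta\equiv0$ on a component of $\Sigma$. This component contains a whole vertical line, which contradicts the height bound.

\emph{Step 4: existence.} For large $\mu$, a solution of \eqref{cap} close to $-H[0]/\mu$ exists by the contraction principle. The set of $\mu>0$ for which a solution exists is open by the implicit function theorem, since the linearization is invertible on bounded H\"older functions. It is closed in $(0,\infty)$ by Steps 2 and 3. So solutions exist for all $\mu>0$, with $\|u\|_{2,\alpha}$ bounded as $\mu\to0$.

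Lemma \ref{limits} now gives ordered solutions $u^\pm$ of $H[u]=0$. The area of a graph is the integral of a strictly convex function of $\nabla u$ that does not depend on $u$. Hence $w=u^+-u^-$ satisfies a uniformly elliptic equation $\dv_\F(\mathbf{a}\nabla w)=0$ on each leaf. By \eqref{summable}, $w$ is square integrable, so Caccioppoli's inequality gives $\nabla w=0$. Dense leaves have infinite area, so $w=0$. Thus $u:=u^+$ is continuous, and Lemma \ref{harnack}(ii) shows that $g\in\MM(\F)$.

\emph{Step 5: stability.} On the leaves of $h(\F)$, the function $\Theta=g(X,N)$ is a Jacobi field, bounded above and below by positive constants. The quadratic form in condition C equals $\int\Theta^2|\nabla(f/\Theta)|^2$. Moreover, $h$ is uniformly bi-Lipschitz on the leaves. So if C fails for $h(\F)$, then the hypothesis of Lemma \ref{conformal} holds for $\F$ with $p=0$, and $\F$ has an invariant transverse measure. Otherwise Theorem \ref{main} applies to $h(\F)$.
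\end{proof}

\section{Fibrations with large mean curvature}\label{fibrations}

\begin{proof}[Proof of Theorem \ref{nobound}]
Let $M_0$ be the mapping torus of a pseudo-Anosov map $\psi$ of a closed orientable surface, and let $\gamma$ be an essential simple closed curve in a fibre. Then $M_0\setminus\gamma$ is hyperbolic \cite{LM}. Let $m$ be the meridian of $\gamma$, and let $l$ be the longitude determined by the fibre. Dehn filling along $m+nl$ produces a fibred manifold $M_n$, whose monodromy is $\psi$ composed with a power of the Dehn twist along $\gamma$. The curve $l$ still lies in a fibre of $M_n$.

By Thurston's Dehn surgery theorem \cite{Thurston,NZ}, $M_n$ is hyperbolic for large $n$. The complex lengths $\mathsf{u}_n$ and $\mathsf{v}_n$ of $m$ and $l$ tend to zero and satisfy
\[
\mathsf{u}_n+n\mathsf{v}_n=2\pi i .
\]
Let $a_n$ be the deck transformation of $\mathbb{H}^3$ that corresponds to $l$. Then $a_n^{\lfloor n/4\rfloor}$ is a screw motion whose complex length tends to $\pi i/2$.

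Suppose that, for infinitely many $n$, the fibration is isotopic to a smooth foliation with mean curvature at most $\Lambda$ in absolute value. This foliation is again a fibration. Lift it to a submersion $f_n:\mathbb{H}^3\to\R$. Since $l$ lies in a fibre, $f_n\circ a_n=f_n$. So $f_n$ is periodic along the axis of $a_n$, and its restriction to the axis has a critical point. After applying isometries, we may assume that this point is a fixed point $o$ and that the axis is a fixed geodesic.

The sets $E_n:=\{f_n<f_n(o)\}$ are invariant under $a_n$, and $\p E_n$ is tangent to the axis at $o$. By (R), a subsequence converges to a set $E$ whose boundary is $C^1$, contains $o$, and is tangent to the axis there. On the other hand, $E$ is invariant under the limit of $a_n^{\lfloor n/4\rfloor}$, which is the rotation by $\pi/2$ about the axis. No plane that contains the axis is invariant under this rotation. This contradiction proves the theorem.
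\end{proof}

\appendix
\section{Expanding foliations}\label{examples}

\begin{example}
The weak stable foliation of the geodesic flow of a closed hyperbolic surface is smooth and has dense leaves. Its holonomy along long orbit segments has exponentially large derivative, so it is expanding. It is transverse to the fibres of the unit tangent bundle, and the Sasaki metric is invariant under the rotation of these fibres. Both Theorem \ref{expanding} and Theorem \ref{killing} apply.
\end{example}

\begin{example}
We now give examples on manifolds of hyperbolic type. Transversely affine foliations of this kind were studied by Meigniez \cite{Meigniez}.

Let $\psi$ be a pseudo-Anosov map of a closed orientable surface $S$ with a real eigenvalue $\lambda>1$ on $H^1(S;\R)$. Then $\lambda^{-1}$ is an eigenvalue too. Write the mapping torus as $M=(S\times\R)/\langle\varsigma\rangle$, where $t\circ\varsigma=t+1$. There is a closed, non-exact $1$-form $\theta$ on $S\times\R$ with $\varsigma^*\theta=\lambda^{-1}\theta$. The form
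\[
\Omega:=dt+\epsilon\lambda^t\theta
\]
descends to $M$, it is nonsingular for small $\epsilon>0$, and $\lambda^{-t}\Omega$ is closed. So $\Omega$ defines a smooth foliation $\F$.

Fix $x\in S$ and use $\int\lambda^{-t}\Omega$ as a coordinate on the transversal $\{x\}\times[-2,3]$. For small $\epsilon$, every leaf meets $\{x\}\times[-1,2]$. The holonomies along a fixed set of generators of $\pi_1(S)$ are small translations, by $-\epsilon$ times the periods of $\theta$. The group of periods is nonzero and invariant under multiplication by $\lambda$, so it is dense in $\R$. Hence every leaf is dense.

It also follows that every point of $S\times[0,1]$ is joined within its leaf to a point with $t\ge3/2$. Repeating this after deck transformations, we see that $t$ is unbounded from above on every leaf in $S\times\R$. Holonomy along a path multiplies $\Omega$-length by $\lambda^{\Delta t}$, so $\F$ is expanding.

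By Theorem \ref{expanding}, the manifold $M$, which admits a hyperbolic structure, carries a nonempty $C^2$-open set of metrics each of which has a foliation by minimal surfaces.
\end{example}

\end{document}
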